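\documentclass[reqno]{amsart}
\usepackage{amsmath}
\usepackage{amsthm}
\usepackage{amssymb}
\usepackage{mathrsfs}
\usepackage{hyperref}

\newcommand{\ZFC}{{\rm ZFC}}
\newcommand{\NS}{{\mathop{\rm NS}}}
\newcommand{\Tr}{{\mathop{\rm Tr}}}
\newcommand{\Refl}{{\mathop{\rm Refl}}}
\newcommand{\wc}{{\mathop{\rm wc}}}
\newcommand{\cf}{\operatorname{cf}}
\newcommand{\ot}{\operatorname{ot}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Link}{\operatorname{Link}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\st}{:}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}


\begin{document}

\title{Supercompactness and the monadic theory of well-orders}
\author{Claude}
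\date{Autonomous unpublished manuscript}

\begin{abstract}
Shelah asked whether the monadic second-order theory of well-orders can be decidable. We show that large cardinals rule this out. If there is a supercompact cardinal, then this theory is many-one equivalent to full second-order logic and has the same L\"owenheim number. The main step is that, when $\kappa$ is supercompact, every binary relation on a set of size less than $\kappa$ is uniformly definable from parameters in the boolean algebra $\mathscr{P}(\kappa^{++})/\NS_{\kappa^{++}}$ equipped with the trace operation. We obtain the same equivalence from a proper class of strongly compact cardinals, and we prove that Martin's Maximum implies that the monadic theory of $\omega_\omega$ is undecidable. We do not settle whether undecidability is provable in $\ZFC$ alone.
\end{abstract}

\maketitle

\section{Introduction}\label{section_introduction}

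For an ordinal $\alpha$ of uncountable cofinality, the \emph{trace} of a set $X\subseteq\alpha$ is
\[\Tr(X)=\{\delta<\alpha\st \cf(\delta)>\omega\text{ and $X\cap\delta$ is stationary in $\delta$}\}.\]
This operation is well defined modulo the nonstationary ideal. We call the boolean algebra $\mathscr{P}(\alpha)/\NS_\alpha$, equipped with $\Tr$, the \emph{trace algebra} of $\alpha$ and denote it by $\T(\alpha)$. Many reflection principles are first-order statements about $\T(\alpha)$, and every such statement can be expressed in the \emph{monadic} language of $(\alpha,<)$, in which one quantifies over elements and subsets of $\alpha$. The monadic language also reaches the weakly compact ideal. By Sun's characterization of weakly compact sets \cite{Sun}, the principle $\Refl_\wc(\kappa)$ studied by Cody \cite{Cody} is a monadic statement about a weakly compact cardinal $\kappa$, with the sets of inaccessible and of weakly compact cardinals below $\kappa$ as parameters. Such principles are usually investigated one at a time. In this article we ask whether they can be classified all at once.

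The \emph{monadic theory of well-orders} is the set of monadic sentences true in every well-order. B\"uchi proved that the monadic theory of the ordinals below $\omega_2$ is decidable (see \cite{BuchiSiefkes} and \cite{Shelah75}). Shelah \cite{Shelah75} showed that the monadic theory of $\omega_2$ and the first-order theory of $\T(\omega_2)$ are recursive in each other, and he conjectured that the monadic theory of well-orders is decidable if $V=L$ and there is no weakly compact cardinal. Starting from a weakly compact cardinal, Gurevich, Magidor and Shelah \cite{GMS} produced forcing extensions in which the monadic theory of $\omega_2$ has any prescribed Turing degree, and one in which it interprets the full second-order theory of $\omega_2$. Lifsches and Shelah \cite{LifschesShelah} forced it to be arbitrarily complicated without using large cardinals. In these results the complexity is put in by forcing, so they leave open the possibility of a universe in which it is absent. Shelah later asked \cite[Problem 2.7]{Shelah702} whether the monadic theory of well-orders can be decidable.

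We show that in the presence of large cardinals the answer is no, and that the theory is then as complicated as it could be.

\begin{theorem}\label{theorem_main}
Suppose that there is a supercompact cardinal, or that there is a proper class of strongly compact cardinals. Then the monadic theory of well-orders is many-one equivalent to the set of valid sentences of full second-order logic. In particular, it is undecidable. Moreover, monadic logic on well-orders has the same L\"owenheim number as second-order logic.
\end{theorem}

Here the L\"owenheim number is the least cardinal $\lambda$ such that every satisfiable sentence has a model of size at most $\lambda$. For the class of all linear orders, the equivalence with second-order logic was proved by Gurevich and Shelah \cite{GurevichShelah} under a weak set-theoretic assumption. Their coding uses dense orders and is not available in the ordinals. Notice that the second hypothesis of Theorem \ref{theorem_main} is preserved by set forcing, so under that hypothesis no set forcing makes the theory decidable.

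The supercompact case comes from the following theorem about a single trace algebra. An \emph{antichain} is a set of pairwise disjoint nonzero elements.

\begin{theorem}\label{theorem_supercompact}
There are first-order formulas $\varphi(x,\vec p\,)$ and $\psi(x,y,\vec p\,)$ with the following property. If $\kappa$ is supercompact and $R$ is a binary relation on a nonempty set $I$ of size less than $\kappa$, then for some parameters $\vec p$ in $\T(\kappa^{++})$, the formula $\varphi$ defines an antichain on which $\psi$ defines a structure isomorphic to $(I,R)$.
\end{theorem}

The idea of coding a graph by reflection between stationary sets comes from \cite{GMS}. Without forcing we cannot prescribe which sets reflect where, and the reflection supplied by a supercompact cardinal seems at first to treat all stationary sets alike. We get around this by using the points of cofinality $\kappa$, at which a supercompactness embedding is discontinuous. Below an ordinal of cofinality $\nu^{++}$, where $\nu<\kappa$ resembles $\kappa$, the points of cofinality $\nu$ can be recognized by their failure to reflect in a certain set. Thus the trace algebra can detect that two sets reflect at points of the \emph{same} cofinality $\nu$. A Laver function then assigns an edge of the graph to each $\nu$.

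Forcing axioms answer Shelah's question in the same way, by a different argument and at a much smaller ordinal.

\begin{theorem}\label{theorem_mm}
Martin's Maximum implies that the monadic theory of $\omega_\omega$ and the monadic theory of well-orders are undecidable.
\end{theorem}

Section \ref{section_preliminaries} contains the combinatorial tools. In Section \ref{section_logic} we show in $\ZFC$ how definable antichains yield a reduction of second-order logic. Theorem \ref{theorem_supercompact} is proved in Section \ref{section_supercompact}, the proof of Theorem \ref{theorem_main} is completed in Section \ref{section_strongly_compact}, and Theorem \ref{theorem_mm} is proved in Section \ref{section_mm}. Our methods do not settle Shelah's question in $\ZFC$ alone, and we discuss this in Section \ref{section_questions}.

\section{Preliminaries}\label{section_preliminaries}

We write $E^\alpha_\nu$ and $E^\alpha_{<\nu}$ for the sets of limit ordinals below $\alpha$ of cofinality $\nu$ and of cofinality less than $\nu$. A set $X$ is \emph{stationary in $\gamma$} if $X\cap\gamma$ is, and ``almost all $\delta<\gamma$'' means all $\delta$ in some club subset of $\gamma$. A function is \emph{normal} if it is strictly increasing and continuous. We use the same letter for a set and for its class in the trace algebra, and we reserve $\leq$, $\wedge$ and $\vee$ for the algebra.

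\begin{remark}\label{remark_basic}
We will use the following facts without further comment. Let $\cf(\alpha)>\omega$.
\begin{enumerate}
\item Almost all $\delta<\alpha$ satisfy $\cf(\delta)<\cf(\alpha)$.
\item Suppose $\pi:\beta\to\alpha$ is normal and cofinal. Then $X$ is stationary in $\alpha$ if and only if $\pi^{-1}[X]$ is stationary in $\beta$. For limit $\delta<\beta$ we have $\cf(\pi(\delta))=\cf(\delta)$, and $\pi(\delta)\in\Tr(X)$ if and only if $\delta\in\Tr(\pi^{-1}[X])$. Hence $\T(\alpha)\cong\T(\cf(\alpha))$.
\item The statements ``$\cf(\delta)>\omega$'' and ``$X$ is stationary in $\delta$'' are monadic. So from a first-order sentence $\theta$ one can compute a monadic sentence which holds in an ordinal $\beta$ if and only if $\cf(\beta)>\omega$ and $\T(\beta)\models\theta$.
\end{enumerate}
\end{remark}

The next lemma is a consequence of Shelah's theorem on partial squares at successors of regular cardinals \cite{Shelah351}. We include a proof.

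\begin{lemma}\label{lemma_square}
Suppose $\nu$ is regular and uncountable, and let $\sigma=\nu^{++}$.
\begin{enumerate}
\item There are a stationary $S\subseteq E^\sigma_\nu$ and a function $f:\sigma\to\nu$ such that every $\delta\in S$ has a club subset $C_\delta$ which $f$ maps normally onto a club subset of $\nu$.
\item If $0<\chi\leq\sigma$, there are a function $h:\sigma\to\chi$ and stationary sets $S_t\subseteq E^\sigma_\nu$ for $t<\chi$ such that whenever $\delta\in S_t$ we have $h(\alpha)=t$ for almost all $\alpha<\delta$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $0<\alpha<\sigma$ fix a surjection $e_\alpha:\nu^+\to\alpha$. If $0<\alpha<\beta<\sigma$, then for almost all $i<\nu^+$ we have $\alpha\in e_\beta[i]$ and $e_\beta[i]\cap\alpha=e_\alpha[i]$. For $\delta\in E^\sigma_\nu$ fix a club $c_\delta\subseteq\delta\setminus\{0\}$ of order type $\nu$, and choose one $i<\nu^+$ which works for all of the pairs $\alpha<\delta$ with $\alpha\in c_\delta$. There is a stationary $S\subseteq E^\sigma_\nu$ on which both $i$ and $\eta=\ot(e_\delta[i])<\nu^+$ are constant. Put $N_\alpha=e_\alpha[i]$ and $N_0=\emptyset$. Then
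\[c_\delta\subseteq N_\delta\quad\text{and}\quad N_\alpha=N_\delta\cap\alpha\qquad\text{for $\delta\in S$ and $\alpha\in c_\delta$.}\]

For (1), it follows that $\alpha\mapsto\ot(N_\alpha)$ maps $c_\delta$ normally onto a club in $\eta$, for every $\delta\in S$. Fix a normal cofinal $r:\nu\to\eta$. Let $f(\alpha)=\xi$ if $\ot(N_\alpha)=r(\xi)$, and let $f(\alpha)=0$ if there is no such $\xi$. The sets $C_\delta=\{\alpha\in c_\delta\st\ot(N_\alpha)\in r[\nu]\}$ are as required.

For (2), let $N_\alpha(\zeta)$ denote the $\zeta$-th element of $N_\alpha$. We claim that for some $\zeta<\eta$ there are $\sigma$ many $\beta$ such that $\{\delta\in S\st N_\delta(\zeta)=\beta\}$ is stationary. Otherwise, by Fodor's lemma, for each $\zeta<\eta$ there is $b_\zeta<\sigma$ such that $N_\delta(\zeta)<b_\zeta$ for all but nonstationarily many $\delta\in S$. Then some $\delta\in S$ above $\sup_{\zeta<\eta}b_\zeta$ has $N_\delta$ bounded in $\delta$, which is impossible. Fix such a $\zeta$ and distinct such ordinals $\beta_t$ for $t<\chi$. Let $S_t=\{\delta\in S\st N_\delta(\zeta)=\beta_t\}$. Let $h(\alpha)=t$ if $N_\alpha(\zeta)$ exists and equals $\beta_t$, and let $h(\alpha)=0$ if there is no such $t$. If $\delta\in S_t$, then $h$ has value $t$ on a final segment of $c_\delta$.
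\end{proof}

Suppose $j:V\to M$ is an elementary embedding with critical point $\kappa$. Define
\[\pi_j(\beta)=\sup\{j(\xi)+1\st\xi<\beta\}.\]
The function $\pi_j$ is normal, and $\pi_j(\beta)=j(\beta)$ whenever $\cf(\beta)<\kappa$. This has two consequences.
\begin{enumerate}
\item[(J1)] If $X\cap E^\alpha_{<\kappa}$ is stationary in $\alpha$, then $j(X)$ is stationary in $\pi_j(\alpha)$, in $V$ and hence in $M$.
\item[(J2)] If $\lambda$ is regular and uncountable, $B\subseteq\lambda$ and $\pi_j(\lambda)\in j(B)$, then $B$ is stationary. Indeed, $\pi_j(\lambda)$ is a limit point of $j(C)$ for every club $C\subseteq\lambda$.
\end{enumerate}
The following two reflection lemmas are standard, and the argument goes back to Solovay.

\begin{lemma}\label{lemma_sc_reflection}
Suppose $\kappa$ is strongly compact, $\eta<\kappa\leq\cf(\gamma)$, and $X_0,X_1\subseteq E^\gamma_{<\kappa}$ are stationary in $\gamma$. Then $\{\delta\in\Tr(X_0)\cap\Tr(X_1)\st\eta<\cf(\delta)<\kappa\}$ is stationary in $\gamma$.
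\end{lemma}

\begin{proof}
We may assume that $\gamma$ is regular. Let $j:V\to M$ be the ultrapower by a fine $\kappa$-complete ultrafilter on $P_\kappa\gamma$. Since $j[\gamma]$ is covered by a set in $M$ of $M$-cardinality less than $j(\kappa)$, we have $\gamma\leq\cf^M(\pi_j(\gamma))<j(\kappa)$. In particular $\pi_j(\gamma)<j(\gamma)$. Now apply (J1) and (J2).
\end{proof}

\begin{definition}\label{definition_good}
Let $G$ be the class of ordinals whose cofinality is $\mu^{++}$ for some infinite cardinal $\mu$. A cardinal $\nu$ is \emph{good} if it is inaccessible and, for every stationary $X\subseteq E^{\nu^{++}}_{<\nu}$, the set $G\cap\Tr(X)$ is stationary in $\nu^{++}$.
\end{definition}

A \emph{$\sigma$-supercompactness embedding} for $\kappa$ is an elementary $j:V\to M$ with critical point $\kappa$ such that $j(\kappa)>\sigma$ and $M^\sigma\subseteq M$.

\begin{lemma}\label{lemma_good}
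Let $\sigma=\kappa^{++}$ and let $j:V\to M$ be a $\sigma$-supercompactness embedding for $\kappa$. Then $\pi_j(\sigma)<j(\sigma)$, and $M$ satisfies that $\kappa$ is good and $\cf(\pi_j(\sigma))=\kappa^{++}$.
\end{lemma}

\begin{proof}
The restriction of $\pi_j$ to $\sigma$ belongs to $M$, and $M$ computes cardinals and cofinalities correctly up to $\sigma$. So in $M$ the ordinal $\pi_j(\sigma)$ has cofinality $\sigma=\kappa^{++}$, and it therefore lies in $j(G\cap\sigma)$. By (J1) and (J2), $\kappa$ is good. Since $\mathscr{P}(\sigma)\subseteq M$, it is also good in $M$.
\end{proof}

\section{Definable antichains and second-order logic}\label{section_logic}

\begin{definition}
A \emph{scheme} is a pair of first-order formulas $\varphi(x,\vec p\,)$, $\psi(x,y,\vec p\,)$ in the language of trace algebras. It \emph{represents} a structure $(I,R)$ in $\T(\rho)$ if, for some parameters $\vec p$, the formula $\varphi$ defines an antichain $\A$ and $\psi$ defines a relation $\varepsilon$ on $\A$ with $(\A,\varepsilon)\cong(I,R)$.
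\end{definition}

An element $X$ of $\T(\rho)$ \emph{codes} the subset $\{a\in\A\st a\leq X\}$ of an antichain $\A$. If $\rho$ is regular, then every subset of $\A$ of size at most $\rho$ is coded, namely by its supremum, which is given by a diagonal union. Larger subsets need not be coded. Since we will have to quantify over all $\rho$ and all parameters, we must make sure that a large antichain cannot pass for a model of an unsatisfiable second-order sentence. The following lemma, which needs no large cardinals, does this.

\begin{lemma}\label{lemma_translation}
For every scheme there is a computable map $\tau\mapsto\tau^*$ from second-order sentences to first-order sentences about trace algebras such that the following hold for every regular uncountable $\rho$.
\begin{enumerate}
\item If $\alpha=\beth_\alpha$, the sentence $\tau$ has a model in $V_\alpha$, and the scheme represents $(V_\alpha,\in)$ in $\T(\rho)$, then $\T(\rho)\models\tau^*$.
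\item If $\T(\rho)\models\tau^*$, then $\tau$ has a model of size less than $\rho$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $T$ be the finite theory consisting of extensionality, closure under the G\"odel operations, the power set axiom, ``every set is equinumerous with an ordinal'' and ``every well-ordering is isomorphic to an ordinal.'' Transitive models of $T$ satisfy $\Delta_0$-separation, and $V_\alpha\models T$ whenever $\alpha=\beth_\alpha$. Let $\tau^*$ say that there are parameters for which the scheme defines a nonempty antichain $\A$ and a relation $\varepsilon$ on $\A$ such that
\begin{enumerate}
\item[(a)] $(\A,\varepsilon)$ satisfies $T$ and the set-theoretic sentence ``$\tau$ has a model,''
\item[(b)] every nonempty coded subset of $\A$ has an $\varepsilon$-minimal element, and
\item[(c)] for every $a\in\A$ and every coded $B\subseteq\A$ there is $b\in\A$ whose $\varepsilon$-members are exactly the $\varepsilon$-members of $a$ which lie in $B$.
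\end{enumerate}
Then (1) is clear.

For (2), fix parameters witnessing $\tau^*$. Since countable subsets of $\A$ are coded, (b) implies that $\varepsilon$ is wellfounded. So $(\A,\varepsilon)$ is isomorphic to a transitive model $M$ of $T$. By (c), if $a\in M$ then every subset of $a$ of size at most $\rho$ belongs to $M$.

We claim that $\rho\notin M$. Otherwise $\mathscr{P}(\rho)\subseteq M$, and so $\mathscr{P}(\rho)\in M$ by the power set axiom. Consider the collection of those $X\subseteq\rho$ whose class is an ordinal of $(\A,\varepsilon)$, with the relations induced on it by $\varepsilon$ and by equality modulo $\NS_\rho$. These are defined from representatives of the parameters by formulas whose quantifiers range over $\rho$ and $\mathscr{P}(\rho)$. By $\Delta_0$-separation and the power set axiom, the quotient ordering belongs to $M$. It is a well-ordering whose order type is the height of $M$. Since $M\models T$, it is isomorphic to an ordinal in $M$, a contradiction.

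Thus every member of $M$ has size less than $\rho$, and hence $M$ computes all power sets correctly. So a structure which $M$ believes to be a model of $\tau$ really is one, and it has size less than $\rho$.
\end{proof}

\section{Coding a relation with a supercompact cardinal}\label{section_supercompact}

Throughout this section $\kappa$ is supercompact and $\sigma=\kappa^{++}$. By Laver's theorem \cite{Laver}, we may fix $\ell:\kappa\to V_\kappa$ such that for every $x\in V_\kappa$ there is a $\sigma$-supercompactness embedding $j$ for $\kappa$ with $j(\ell)(\kappa)=x$. We write $G$ for the restriction to $\sigma$ of the class in Definition \ref{definition_good}, and we let
\[\Gamma=\{\gamma<\sigma\st\cf(\gamma)=\nu^{++}\text{ for some good $\nu<\kappa$}\}.\]

Fix a cardinal $\chi$ with $0<\chi<\kappa$. By Lemma \ref{lemma_square}(2), there are $h:\sigma\to\chi$ and stationary sets $S_t\subseteq E^\sigma_\kappa$ for $t<\chi$ such that $h$ has value $t$ almost everywhere below each point of $S_t$. The sets $S_t$ are pairwise disjoint, and they will form the antichain. Let $S=\bigcup_{t<\chi}S_t$ and $D_t=h^{-1}[\{t\}]$. For $X\subseteq\sigma$ define
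\[\widehat X=S\cap\Tr(X)\qquad\text{and}\qquad\supp(X)=\{t<\chi\st\widehat X\cap S_t\text{ is stationary}\}.\]
By the choice of $h$,
\begin{equation}\label{equation_support}
\widehat{X\cap D_t}=\widehat X\cap S_t\qquad\text{and}\qquad\widehat{D_t}=S_t.
\end{equation}
Call $X$ \emph{positive} if $\widehat X$ is stationary. Since $\chi<\sigma$, this holds if and only if $\supp(X)\neq\emptyset$.

Now let $R\subseteq\chi\times\chi$. For $i<2$, let $A^R_i$ be the set of all $\delta<\sigma$ such that
\begin{enumerate}
\item $\cf(\delta)$ is an inaccessible cardinal $\nu<\kappa$,
\item $\ell(\nu)$ is a pair $(t_0,t_1)$ belonging to $R$, and
\item $h(\alpha)=t_i$ for almost all $\alpha<\delta$.
\end{enumerate}
Let $\Link_R(X_0,X_1)$ be the statement that there are $Y_0\leq A^R_0\wedge\Tr(X_0)$ and $Y_1\leq A^R_1\wedge\Tr(X_1)$ such that
\begin{equation}\label{equation_link}
\Gamma\wedge\Tr(Y_0)\wedge\Tr(Y_1)\not\leq\Tr\bigl(G\wedge\Tr(Y_0\vee Y_1)\bigr).
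\end{equation}
This is a fixed first-order formula over $\T(\sigma)$ with parameters $\Gamma$, $G$, $A^R_0$ and $A^R_1$. Notice that it remains true when $X_0$ and $X_1$ are enlarged.

\begin{lemma}\label{lemma_link}
Suppose $X_0\subseteq D_{t_0}$ and $X_1\subseteq D_{t_1}$ are positive. Then $\Link_R(X_0,X_1)$ holds if and only if $(t_0,t_1)\in R$.
\end{lemma}

\begin{proof}
Suppose $\Link_R(X_0,X_1)$ holds. Choose representatives $Y_i\subseteq A^R_i\cap\Tr(X_i)$ of the witnesses. By \eqref{equation_link}, there is $\gamma\in\Gamma$ such that $Y_0$ and $Y_1$ are stationary in $\gamma$ while $G\cap\Tr(Y_0\cup Y_1)$ is not. Let $\cf(\gamma)=\nu^{++}$, where $\nu$ is good, and fix $i<2$. If $Y_i\cap E^\gamma_{<\nu}$ were stationary in $\gamma$, then $G\cap\Tr(Y_i)$ would be stationary in $\gamma$ by the goodness of $\nu$. Since almost all points below $\gamma$ have cofinality at most $\nu^+$, there is therefore $\delta_i\in Y_i$ of cofinality $\nu$ or $\nu^+$. Members of $A^R_i$ have inaccessible cofinality, so $\cf(\delta_i)=\nu$. It follows that $\ell(\nu)\in R$, and that almost everywhere below $\delta_i$ the value of $h$ is the $i$-th coordinate of $\ell(\nu)$. But $X_i\subseteq D_{t_i}$ is stationary in $\delta_i$, so this coordinate is $t_i$. Thus $(t_0,t_1)=\ell(\nu)\in R$.

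Conversely, suppose $(t_0,t_1)\in R$. Let $j:V\to M$ be a $\sigma$-supercompactness embedding for $\kappa$ with $j(\ell)(\kappa)=(t_0,t_1)$, and let $\pi$ be the restriction of $\pi_j$ to $\sigma+1$. Then $\pi\in M$ and $j(R)=R$. Put $B_i=A^R_i\cap\Tr(X_i)$.

We claim that if $\alpha\in\widehat{X_i}$, then $\pi(\alpha)\in j(B_i)$ and $\cf^M(\pi(\alpha))=\kappa$. The second assertion holds because $\cf(\alpha)=\kappa$, $\pi\in M$ and $M^\sigma\subseteq M$. By \eqref{equation_support} we have $\alpha\in S_{t_i}$, so there is a club $C\subseteq E^\alpha_{<\kappa}$ on which $h$ has value $t_i$. The set $\pi[C]=j[C]$ belongs to $M$ and is club in $\pi(\alpha)$, and $j(h)$ has value $j(t_i)=t_i$ on it. In $M$, the cardinal $\kappa<j(\kappa)$ is inaccessible and $j(\ell)(\kappa)=(t_0,t_1)\in j(R)$. Hence $\pi(\alpha)\in j(A^R_i)$. Finally, $X_i\cap C$ is stationary in $\alpha$, so $\pi(\alpha)\in j(\Tr(X_i))$ by (J1). This proves the claim.

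Let $W$ be the set of $\gamma<\sigma$ for which there is a good $\nu<\kappa$ such that $\cf(\gamma)=\nu^{++}$ and both $B_0\cap E^\sigma_\nu$ and $B_1\cap E^\sigma_\nu$ are stationary in $\gamma$. Since $X_i$ is positive, $\pi[\widehat{X_i}]$ is stationary in $\pi(\sigma)$. So the claim and Lemma \ref{lemma_good} show that $\pi(\sigma)\in j(W)$, with $\kappa$ in the role of $\nu$. By (J2), $W$ is stationary. As $\kappa<\sigma$, a single $\nu$ works for all $\gamma$ in some stationary $W'\subseteq W$.

Let $Y_i=B_i\cap E^\sigma_\nu$. Then $W'\subseteq\Gamma\cap\Tr(Y_0)\cap\Tr(Y_1)$. Every point of $\Tr(Y_0\cup Y_1)$ has cofinality greater than $\nu$. Since $\nu$ is a limit cardinal, no point of cofinality $\nu^+$ is in $G$. So every point of $G\cap\Tr(Y_0\cup Y_1)$ has cofinality at least $\nu^{++}$, and this set is nonstationary in each $\gamma\in W'$. Thus \eqref{equation_link} holds.
\end{proof}

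\begin{proof}[Proof of Theorem \ref{theorem_supercompact}]
We may assume that $I$ is the cardinal $\chi$ above. For any $Q\subseteq\chi\times\chi$, let $\Theta_Q(X_0,X_1)$ say that $\Link_Q(X_0',X_1')$ holds for all positive $X_0'\leq X_0$ and $X_1'\leq X_1$. Positivity is first-order in the parameter $S$, so $\Theta_Q$ is a fixed formula in which only the parameters depend on $Q$. We claim that
\begin{equation}\label{equation_theta}
\Theta_Q(X_0,X_1)\iff\supp(X_0)\times\supp(X_1)\subseteq Q.
\end{equation}
If $\Theta_Q(X_0,X_1)$ holds and $t_i\in\supp(X_i)$, then the sets $X_i\cap D_{t_i}$ are positive by \eqref{equation_support}, so $(t_0,t_1)\in Q$ by Lemma \ref{lemma_link}. Conversely, assume the right side of \eqref{equation_theta} and let $X_i'\leq X_i$ be positive. Choose $t_i\in\supp(X_i')\subseteq\supp(X_i)$. By Lemma \ref{lemma_link}, $\Link_Q$ holds of the sets $X_i'\cap D_{t_i}$, and hence of the sets $X_i'$.

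Let $\Delta$ be the identity relation on $\chi$, and call $X$ \emph{pure} if $X$ is positive and $\Theta_\Delta(X,X)$ holds. By \eqref{equation_theta}, $X$ is pure if and only if $\supp(X)=\{t\}$ for some $t$, and in that case $\widehat X\leq S_t=\widehat{D_t}$. Let $\varphi(x)$ say that $x$ is a maximal element of $\{\widehat X\st X\text{ is pure}\}$. Then $\varphi$ defines the antichain $\{S_t\st t<\chi\}$. Let $\psi(x,y)$ say that there are $X_0,X_1$ with $\widehat{X_0}=x$, $\widehat{X_1}=y$ and $\Theta_R(X_0,X_1)$. By \eqref{equation_theta}, $\psi(S_s,S_t)$ holds if and only if $(s,t)\in R$.
\end{proof}

\begin{corollary}\label{corollary_supercompact}
Suppose $\kappa$ is supercompact, and let $\tau\mapsto\tau^*$ be the map of Lemma \ref{lemma_translation} for the scheme of Theorem \ref{theorem_supercompact}. For every second-order sentence $\tau$, the following are equivalent.
\begin{enumerate}
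\item $\tau$ has a model.
\item $\T(\kappa^{++})\models\tau^*$.
\item $\T(\rho)\models\tau^*$ for some regular uncountable $\rho$.
\end{enumerate}
\end{corollary}

\begin{proof}
By Magidor's theorem \cite{Magidor}, every satisfiable second-order sentence has a model of size less than $\kappa$, and hence a model in $V_\alpha$ for some $\alpha=\beth_\alpha<\kappa$. So (1) implies (2) by Theorem \ref{theorem_supercompact} and Lemma \ref{lemma_translation}(1). Clearly (2) implies (3), and (3) implies (1) by Lemma \ref{lemma_translation}(2).
\end{proof}

\section{Coding a relation with strongly compact cardinals}\label{section_strongly_compact}

The proof of Lemma \ref{lemma_good} needs the closure of $M$, which strong compactness does not provide. We use a different scheme, in which each point of the structure gets a strongly compact cardinal of its own.

\begin{theorem}\label{theorem_strongly_compact}
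There is a scheme with the following property. If $\chi$ is an infinite cardinal and there are at least $\chi$ strongly compact cardinals above $\chi$, then there is a regular $\sigma$ such that the scheme represents $(\chi,R)$ in $\T(\sigma)$ for every $R\subseteq\chi\times\chi$.
\end{theorem}

\begin{proof}
Let $\langle\kappa_\xi\st\xi<\chi\rangle$ be an increasing sequence of strongly compact cardinals above $\chi$, so that $\sup_{\zeta<\xi}\kappa_\zeta<\kappa_\xi$ for each $\xi$. Let $\nu$ be a regular cardinal above all of them, and let $\sigma=\nu^{++}$. Let $F_\xi$ be the set of limit $\delta<\sigma$ for which $\xi$ is least such that $\cf(\delta)<\kappa_\xi$. The sets $F_\xi$ are stationary and pairwise disjoint. Let $F$ be their union, and let $K$ be the union of those with $\xi$ even.

Write $X^+=X\vee\Tr(X)$. Call $X$ \emph{level} if $0\neq X\leq F$ and for all nonzero $X_0,X_1\leq X$ we have
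\begin{equation}\label{equation_level}
\Tr(X_0)\wedge\Tr(X_1)\not\leq\Tr(X^+\wedge K)\wedge\Tr(X^+\setminus K).
\end{equation}
We claim that a nonzero $X\leq F$ is level if and only if $X\leq F_\xi$ for some $\xi$.

Suppose $X\subseteq F_\xi$ and $X_0,X_1\subseteq X$ are stationary. By Lemma \ref{lemma_sc_reflection}, the set $F_\xi\cap\Tr(X_0)\cap\Tr(X_1)$ is stationary. Let $\delta$ belong to it. Almost all points below $\delta$ have cofinality less than $\kappa_\xi$, and every point of $X^+$ has cofinality at least $\sup_{\zeta<\xi}\kappa_\zeta$. So $X^+\setminus F_\xi$ is nonstationary in $\delta$, and one of $X^+\cap K$ and $X^+\setminus K$ is nonstationary in $\delta$. This gives \eqref{equation_level}.

Now suppose that $X\leq F$ is not below any $F_\xi$. Since $\chi<\sigma$, there are $\zeta<\xi$ such that $X_0=X\cap F_\zeta$ and $X_1=X\cap F_\xi$ are stationary. Let $\delta\in\Tr(X_0)\cap\Tr(X_1)$. Then $X^+\cap F_\zeta$ is stationary in $\delta$, and we check that $X^+\cap F_{\zeta+1}$ is as well. This is clear if $\xi=\zeta+1$. Otherwise $\cf(\delta)\geq\kappa_{\zeta+1}$, and $\Tr(X_0)\cap F_{\zeta+1}$ is stationary in $\delta$ by Lemma \ref{lemma_sc_reflection}. One of $F_\zeta$ and $F_{\zeta+1}$ is contained in $K$ and the other is disjoint from $K$. So \eqref{equation_level} fails, and the claim is proved.

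Thus the formula ``$x$ is a maximal level element'' defines the antichain $\{F_\xi\st\xi<\chi\}$ from the parameters $F$ and $K$. Given a nonempty $R$, list it, possibly with repetitions, as $\{(r_0(t),r_1(t))\st t<\chi\}$. Take $h:\sigma\to\chi$ and $S_t\subseteq E^\sigma_\nu$ from Lemma \ref{lemma_square}(2). Let $S=\bigcup_{t<\chi}S_t$, and for $i<2$ let
\[Z_i=\{\alpha<\sigma\st\alpha\in F_{r_i(h(\alpha))}\}.\]
Every $F_\xi$ is stationary in every point of cofinality $\nu$. So for $\delta\in S_t$, the set $Z_i\cap F_\xi$ is stationary in $\delta$ if and only if $\xi=r_i(t)$. Hence
\[(\zeta,\xi)\in R\iff S\wedge\Tr(Z_0\wedge F_\zeta)\wedge\Tr(Z_1\wedge F_\xi)\neq0.\]
If $R$ is empty, the same formula works with $S=\emptyset$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem_main}]
Under either hypothesis there is a scheme for which the map of Lemma \ref{lemma_translation} has the following property: a second-order sentence $\tau$ is satisfiable if and only if $\T(\rho)\models\tau^*$ for some regular uncountable $\rho$. For a supercompact cardinal this is Corollary \ref{corollary_supercompact}. For a proper class of strongly compact cardinals it follows from Theorem \ref{theorem_strongly_compact} and Lemma \ref{lemma_translation}.

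By Remark \ref{remark_basic}, we can compute from $\tau$ a monadic sentence $\tau^\dagger$ which holds in an ordinal $\alpha$ if and only if $\cf(\alpha)>\omega$ and $\T(\cf(\alpha))\models\tau^*$. Then $\tau$ is valid if and only if $\lnot(\lnot\tau)^\dagger$ is true in every well-order. In the other direction, a monadic sentence $\theta$ is true in every well-order if and only if the second-order sentence ``if $<$ is a well-order then $\theta$'' is valid. This proves the equivalence.

Being a well-order is second-order expressible, so the L\"owenheim number of monadic logic on well-orders is at most that of second-order logic. The reverse inequality holds because, by Lemma \ref{lemma_translation}(2), if $\alpha\models\tau^\dagger$ then $\tau$ has a model of size less than $\cf(\alpha)$.
\end{proof}

\section{Martin's Maximum}\label{section_mm}

We use only the following consequence of Martin's Maximum, proved by Foreman, Magidor and Shelah \cite{FMS}: for every regular $\theta\geq\omega_2$, every stationary $X\subseteq E^\theta_\omega$ contains a closed set of order type $\omega_1$. Applying this to the intersections of $X$ with clubs, we see that $X$ contains a club subset of $\delta$ for stationarily many $\delta\in E^\theta_{\omega_1}$.

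\begin{definition}
Let $B$ be a set of ordinals and let $\cf(\gamma)>\omega$. A set $X\subseteq E^\gamma_\omega$ is \emph{$B$-covered in $\gamma$} if $B\cap\Tr(Y)$ is stationary in $\gamma$ for every $Y\subseteq X$ which is stationary in $\gamma$. If there is a largest $B$-covered set modulo $\NS_\gamma$, we denote its class by $N_B(\gamma)$.
\end{definition}

The statement ``$X$ represents $N_B(\gamma)$'' is monadic. The next lemma shows that a single set $B$ can be made to name different sets at different points of a descending chain.

\begin{lemma}\label{lemma_names}
Assume Martin's Maximum. Let $n<\omega$, let $\theta_k=\omega_{2(n-k)+2}$ for $k\leq n$, and let $u_i:n+1\to\omega$ for $i<4$. There are pairwise disjoint sets $D_p\subseteq E^{\omega_\omega}_\omega$ for $p<\omega$, sets $B_i\subseteq E^{\omega_\omega}_{\omega_1}$ for $i<4$, and nonempty sets $\Gamma_k\subseteq E^{\omega_\omega}_{\theta_k}$ for $k\leq n$, such that whenever $\gamma\in\Gamma_k$,
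\begin{enumerate}
\item every $D_p$, and every $\Gamma_l$ with $k<l\leq n$, is stationary in $\gamma$, and
\item $D_{u_i(k)}\cap\gamma$ represents $N_{B_i}(\gamma)$ for each $i<4$.
\end{enumerate}
\end{lemma}

\begin{proof}
By downward induction on $k\leq n$ we construct subsets $D_p$, $B_i$ and $\Gamma_l$ (for $l>k$) of $\theta_k$ such that, with $\Gamma_k=\{\theta_k\}$, conditions (1) and (2) hold at all points of $\bigcup_{l\geq k}\Gamma_l$. The case $k=0$ is the lemma.

If $k=n$, partition $E^{\omega_2}_\omega$ into stationary sets $D_p$, let $U=\emptyset$ and let $f$ be constant. If $k<n$, then $\theta_k=\theta_{k+1}^{++}$, and we take $S$, $f:\theta_k\to\theta_{k+1}$ and the clubs $C_\gamma$ from Lemma \ref{lemma_square}(1). Let $U$ be the set of all $\alpha$ which are limit points of some $C_\gamma$ with $\alpha<\gamma\in S$. Then $f$ preserves cofinalities on $U$. Put $\alpha\in U$ into $D_p$, $B_i$ or $\Gamma_l$ (for $l>k+1$) exactly when $f(\alpha)$ belongs to the corresponding subset of $\theta_{k+1}$ from the previous step. Put the remaining points of cofinality $\omega$ into $D_0$, and let $\Gamma_{k+1}=S$. In both cases, a point $\delta\in E^{\theta_k}_{\omega_1}\setminus U$ is put into $B_i$ if and only if $D_{u_i(k)}$ contains a club subset of $\delta$.

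Suppose $\gamma\in\Gamma_l$ with $l>k$. Then $\gamma$ has a club subset contained in $U$ which $f$ maps normally onto a club in $\theta_{k+1}$ (if $l=k+1$) or in $f(\gamma)$ (if $l>k+1$). So (1) and (2) hold at $\gamma$ by the inductive hypothesis. Condition (1) holds at $\theta_k$ as well, since for $k<n$ the sets in question are stationary in every point of $S$.

It remains to verify (2) at $\theta_k$. Every stationary subset of $E^{\theta_k}_\omega$ has a stationary subset $Y$ which is contained in a single $D_p$ and on which $f$ is constant. Such a $Y$ is not stationary in any $\delta\in U$, because $f$ is injective on a club subset of $\delta$. If $p\neq u_i(k)$, it follows that $B_i\cap\Tr(Y)=\emptyset$. If $p=u_i(k)$, then $Y$ contains a club subset of $\delta$ for stationarily many $\delta\in E^{\theta_k}_{\omega_1}$. These points lie outside $U$, and hence in $B_i\cap\Tr(Y)$. So a set is $B_i$-covered in $\theta_k$ if and only if it is contained in $D_{u_i(k)}$ modulo $\NS_{\theta_k}$.
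\end{proof}

We use the following standard form of the halting problem. A \emph{system} consists of a finite alphabet $\Sigma$, relations $H,V\subseteq\Sigma^2$ and distinct letters $a,b,c$, such that every $H$-path from $a$ to $c$ contains exactly one $a$ and exactly one $b$. A \emph{solution} is an $H$-path $w_0,\dots,w_n$ from $a$ to $c$ such that, if $m$ is the position of $b$, then $(w_k,w_{k+m})\in V$ whenever $k+m\leq n$.

From a Turing machine one can compute a system which has a solution if and only if the machine halts on the empty tape. Write the successive configurations one after another, each beginning with a separator and padded to a common length $m$. A letter records a symbol of this string, its two neighbors, and whether it belongs to the first configuration. The letters $a$ and $b$ mark the beginnings of the first two configurations. The relation $H$ checks that neighboring letters agree, that the first configuration is the initial one, and that the final letter $c$ follows a halting state. The relation $V$ checks the transition rule, forbids the head to move onto a separator, and allows $c$ beneath any letter.

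\begin{proof}[Proof of Theorem \ref{theorem_mm}]
Given a system, consider the monadic sentence asserting that there are sets $B_0,\dots,B_3$ and pairwise disjoint sets $P_x$ for $x\in\Sigma$ with the properties below. We write $N_i$ for $N_{B_i}$. For $\delta<\gamma$, we write $N_i(\gamma)\sim N_{i'}(\delta)$ if the restriction to $\delta$ of a representative of $N_i(\gamma)$ represents $N_{i'}(\delta)$. Changing the representative affects only nonstationarily many $\delta<\gamma$, so the properties do not depend on this choice.
\begin{enumerate}
\item[(a)] $P_a\neq\emptyset$, and every $\gamma\in\bigcup_xP_x$ has uncountable cofinality and has $N_0(\gamma),\dots,N_3(\gamma)$ defined.
\item[(b)] If $\gamma\in P_x$ and $x\neq c$, then there is $y$ with $(x,y)\in H$ such that stationarily many $\delta\in P_y\cap\gamma$ satisfy $N_1(\gamma)\sim N_0(\delta)$ and $N_3(\gamma)\sim N_2(\delta)$.
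\item[(c)] If $\gamma\in P_a$, then for almost all $\delta<\gamma$, if $\delta\in P_b$ then $N_2(\gamma)\sim N_0(\delta)$.
\item[(d)] If $\gamma\in P_x$ and $y\in\Sigma$, then for almost all $\delta<\gamma$, if $\delta\in P_y$ and $N_2(\gamma)\sim N_0(\delta)$, then $(x,y)\in V$ and $N_3(\gamma)\sim N_1(\delta)$.
\end{enumerate}
We show that this sentence holds in $\omega_\omega$ if the system has a solution, and that the system has a solution if the sentence holds in any ordinal. Both parts of the theorem follow.

Suppose $w_0,\dots,w_n$ is a solution with $w_m=b$. Apply Lemma \ref{lemma_names} with
\[u_0(k)=k,\quad u_1(k)=k+1,\quad u_2(k)=k+m,\quad u_3(k)=k+m+1,\]
and let $P_x=\bigcup\{\Gamma_k\st w_k=x\}$. If $\gamma\in\Gamma_k$, then $\Gamma_l$ is stationary in $\gamma$ exactly when $l>k$. Using the sets $D_p$ as representatives, for $\delta\in\Gamma_l\cap\gamma$ we have $N_i(\gamma)\sim N_{i'}(\delta)$ if and only if $u_i(k)=u_{i'}(l)$. Properties (a)--(d) follow.

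Conversely, suppose (a)--(d) hold in some ordinal, and fix representatives of all the classes $N_i(\gamma)$. We choose ordinals $\gamma_0>\gamma_1>\cdots$, letters $w_k$ with $\gamma_k\in P_{w_k}$, and clubs $C_k\subseteq\gamma_k$. Start with $\gamma_0\in P_a$. Given $\gamma_k$, let $C_k$ witness (c) and (d) at $\gamma_k$. We also require that any two of the finitely many representatives of the classes $N_i(\gamma_l)$, for $l\leq k$, which agree almost everywhere below $\gamma_k$ agree on $C_k$. If $w_k=c$ we stop. Otherwise we use (b) to choose $w_{k+1}$ and $\gamma_{k+1}$ so that $\gamma_{k+1}$ is a limit point of each of $C_0,\dots,C_k$. This is possible because each $C_l\cap\gamma_k$ is club in $\gamma_k$. Thus representatives which agree almost everywhere below one point of the sequence continue to do so below all later points.

Since the ordinals decrease, the process stops, and it produces an $H$-path $w_0,\dots,w_n$ from $a$ to $c$. Let $w_m=b$. We show by induction that $N_2(\gamma_k)\sim N_0(\gamma_{k+m})$ whenever $k+m\leq n$. For $k=0$ this follows from (c). If it holds for $k$, then (d) gives $(w_k,w_{k+m})\in V$ and $N_3(\gamma_k)\sim N_1(\gamma_{k+m})$. If moreover $k+m<n$, then by (b) the representatives of
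\[N_2(\gamma_{k+1}),\quad N_3(\gamma_k),\quad N_1(\gamma_{k+m})\quad\text{and}\quad N_0(\gamma_{k+m+1})\]
all agree almost everywhere below $\gamma_{k+m+1}$. This completes the induction and shows that the path is a solution.
\end{proof}

\section{Questions}\label{section_questions}

\subsection{The large cardinal hypothesis}

By Theorem \ref{theorem_main}, a universe in which the monadic theory of well-orders is decidable has no supercompact cardinal. What is left of Shelah's problem is whether such a universe can exist at all.

\begin{question}
Does $\ZFC$ prove that the monadic theory of well-orders is undecidable? Does this follow from the existence of one strongly compact cardinal, or of a cardinal $\kappa$ at which $\Refl_\wc(\kappa)$ holds?
\end{question}

Each of our three codings uses a stationary subset of a successor cardinal all of whose stationary subsets reflect. No such set exists if $\square_\mu$ holds for every $\mu$, so these arguments cannot give a proof in $\ZFC$.

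\subsection{The weakly compact ideal}

As in \cite{Cody}, let $\Pi^1_1(\kappa)$ be the weakly compact ideal and let $\Tr_\wc(X)$ be the set of $\alpha<\kappa$ such that $X\cap\alpha$ is weakly compact.

\begin{question}
If $\kappa$ is supercompact, must the first-order theory of $\T(\kappa)$, or of $\mathscr{P}(\kappa)/\Pi^1_1(\kappa)$ with the operation $\Tr_\wc$, be undecidable?
\end{question}

The proof of Lemma \ref{lemma_link} does not adapt, since an embedding with critical point $\kappa$ has no points of discontinuity below $\kappa$.

\subsection{Forcing axioms}

The argument of Section \ref{section_mm} codes information along descending sequences of ordinals, so it handles only finite structures.

\begin{question}
Does Martin's Maximum imply that the monadic theory of well-orders is equivalent to second-order logic? Does the Proper Forcing Axiom imply that it is undecidable?
\end{question}

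\end{document}
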